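\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[british]{babel}

\newcommand*{\KK}{\textup{KK}}
\newcommand*{\K}{\textup{K}}
\newcommand*{\XK}{\textup{XK}}
\newcommand*{\PU}{\textup{PU}}
\newcommand*{\id}{\textup{id}}
\newcommand*{\Boot}{\mathcal B}
\newcommand*{\Cuntz}{\mathcal O}
\newcommand*{\Cpt}{\mathbb K}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[The isomorphism problem for Kirchberg $X$-algebras]{The isomorphism problem for Kirchberg $X$-algebras with finitely generated K-theory}
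\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stable and unital Kirchberg $X$-algebras in the bootstrap class with finitely generated $\K$-theory are classified for every finite $T_0$-space~$X$, without assumptions on real rank or boundary maps. Each stable one is described by a labelled finite simplicial complex with an integral $3$-cocycle, and an algorithm computes $\KK_*(X;A,B)$ and decides isomorphism. Isomorphism is thus decidable for purely infinite $C^*$-algebras of finite higher-rank graphs with finitely many ideals. In contrast, it is undecidable which $\K$-groups of subquotients can vanish together.
\end{abstract}

\maketitle

\section{Introduction}

Kirchberg's classification theorem \cite{Kirchberg,Gabe} turns the isomorphism problem for separable nuclear $\Cuntz_\infty$-absorbing $C^*$-algebras with primitive ideal space~$X$ into the problem of recognising $\KK(X)$-equivalent algebras. For finite~$X$ and algebras in the bootstrap class~$\Boot(X)$, the known solutions restrict either the space or the algebras. Filtrated $\K$-theory is a complete invariant exactly over disjoint unions of accordion spaces \cite{MN:Filtrated,BK}. A secondary obstruction class settles unique path spaces and purely infinite graph algebras~\cite{BM}, and reflection functors relate some of the spaces to each other~\cite{Hashimoto}. Bentmann~\cite{Bentmann} allows every finite~$X$ but requires all boundary maps to vanish; for Kirchberg $X$-algebras this means real rank zero and intermediate cancellation. In general, the $\mathrm E$-theoretic bootstrap class embeds into a category of diagrams of module spectra~\cite{Bentmann:order}, but this gives no method for telling two objects apart.

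In this article we remove both kinds of restriction, assuming only that the $\K$-theory is finitely generated. We obtain a classification in the sense in which knots are classified. Every algebra has a finite description, an algorithm decides whether two descriptions give isomorphic algebras, and so the algebras can be listed without repetition (Theorem~\ref{thm:classification}).

The descriptions are geometric. Objects of~$\Boot(X)$ with vanishing boundary maps are $\KK(X)$-equivalent to commutative algebras \cite[\S5]{Bentmann}. This fails for general objects, but we show that one Dixmier--Douady class is all that is missing. Every object with finitely generated $\K$-theory is equivalent to the continuous-trace algebra given by a finite simplicial pair, a labelling of its simplices by points of~$X$, and an integral $3$-cocycle (Theorem~\ref{thm:models}). The reason is Snaith's description of $\K$-theory as a localisation of the stable homotopy of~$\C P^\infty$ \cite{Snaith}; its connection with twisted $\K$-theory is explained in~\cite{ABG}.

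The algorithm does not need its input in this form. It accepts any algebras in~$\Boot(X)$ given by generators and relations, together with explicit presentations of the $\K$-groups of their simple subquotients. It computes the groups $\KK_*(X;A,B)$ and their action on $\K$-theory (Theorem~\ref{thm:KK}), which is the task usually given to a universal coefficient theorem. It then decides equivalence (Theorem~\ref{thm:decide}). Kasparov cycles are avoided altogether: we represent morphisms by fractions of $^*$-homomorphisms that are built from mapping cones and invertible matrices. The algorithm uses exhaustive searches, and we claim no bound on its running time.

The closest earlier result is due to Boyle and Steinberg~\cite{BS}. They combine the classification of unital graph algebras~\cite{ERRS} with the algorithms of Grunewald and Segal~\cite{GS} to decide isomorphism of these algebras, and we use one of their results in our last step. The plan of first computing groups of maps and then appealing to~\cite{GS} comes from algebraic topology \cite{Brown,NW}. The enumerability of $\K$-groups of effectively presented $C^*$-algebras is studied in~\cite{EGMM}.

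We next turn to range questions, and find that they behave quite differently. No algorithm can decide, for a given finite space~$X$, which patterns of vanishing $\K$-groups occur among the subquotients of a Kirchberg $X$-algebra (Theorem~\ref{thm:range}). This holds within the very class of algebras that we classify.

Finally, we apply the classification to finite higher-rank graphs. In rank three and above, the spectral sequence of Evans~\cite{Evans} leaves differentials and extension problems open. We show that the $\K$-theory can nevertheless be computed in every rank, and that isomorphism and stable isomorphism are decidable for the purely infinite algebras with finitely many ideals (Theorem~\ref{thm:graphs}).

\section{Preliminaries}

We fix a finite $T_0$-space~$X$ and use the language of~\cite{MN:Bootstrap}. All $C^*$-algebras are separable. A $C^*$-algebra~$A$ over~$X$ has a subquotient $A(Y)$ for each locally closed set~$Y$. The smallest open set containing~$x$ is~$U_x$, and $\cl x$ is the closure of~$\{x\}$. We write $i_xD$ for the $C^*$-algebra~$D$ concentrated at~$x$, and $\Sigma D=C_0((0,1),D)$. The mapping cone of $\varphi\colon P\to D$ is
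\[
C_\varphi=\{(p,f)\in P\oplus C_0((0,1],D)\mid f(1)=\varphi(p)\}.
\]
The groups $\KK(X;A,B)$ form a $2$-periodic triangulated category whose isomorphisms we call \emph{equivalences}. By \cite[Proposition~3.13]{MN:Bootstrap},
\begin{equation}\label{eq:adjoint}
\KK_*(X;i_x\C,A)\cong\K_*(A(U_x)),\qquad
\KK_*(X;A,i_x\C)\cong\KK_*(A(\cl x),\C).
\end{equation}
The bootstrap class $\Boot(X)$ is the localising subcategory generated by the objects~$i_x\C$. Hence a morphism in $\Boot(X)$ is an equivalence as soon as it is bijective on $\XK(A)=\bigoplus_x\K_*(A(U_x))$. A nuclear algebra lies in $\Boot(X)$ if and only if all $A(\{x\})$ lie in the ordinary bootstrap class \cite[Corollary~4.13]{MN:Bootstrap}. We say that $A$ has \emph{finite type} if $A\in\Boot(X)$ and $\XK(A)$ is finitely generated. All groups $\K_*(A(Y))$ are then finitely generated.

A \emph{Kirchberg $X$-algebra} is a nuclear purely infinite $C^*$-algebra with a homeomorphism from its primitive ideal space onto~$X$. Since $X$ is finite, it absorbs~$\Cuntz_\infty$ \cite{PR,KR}.

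\begin{theorem}[\cite{Kirchberg}, {\cite[Theorem~G]{Gabe}}, {\cite[Corollary~5.5]{MN:Bootstrap}}]\label{thm:Kirchberg}
Two stable Kirchberg $X$-algebras are isomorphic over~$X$ if and only if they are equivalent. Two unital ones are isomorphic over~$X$ if and only if some equivalence preserves the class of the unit. Every object of $\Boot(X)$ is equivalent to a stable Kirchberg $X$-algebra.
\end{theorem}

\begin{lemma}\label{lem:tower}
If $A$ has finite type, there are exact triangles $Q_k\to A_k\to A_{k+1}\to\Sigma Q_k$ for $0\le k<m$ such that $A_0=A$, $A_m=0$, and each $Q_k$ is of the form $i_x\C$ or~$\Sigma i_x\C$.
\end{lemma}

\begin{proof}
Number the points so that $x_j\in U_{x_i}$ implies $j\le i$. Suppose that $\K_*(A(U_{x_j}))=0$ for $j<i$, and put $x=x_i$. Homogeneous generators of $\K_*(A(U_x))$ give a morphism $Q\to A$, where $Q$ is a finite sum of copies of $i_x\C$ and $\Sigma i_x\C$. Its cone has finite type, still has trivial $\K$-theory on $U_{x_j}$ for $j<i$, and has free $\K$-theory on~$U_x$. Repeating the step with a basis kills this group as well. After treating all points we reach an object of $\Boot(X)$ on which $\XK$ vanishes, so it is zero. By the octahedral axiom, the summands of each~$Q$ can be attached one at a time.
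\end{proof}

\section{Effective \texorpdfstring{$C^*$}{C*}-algebras}

This section fixes the input of our algorithms. All constructions are uniform: one algorithm, independent of~$X$, transforms programs for the given data into programs for the result. \emph{Enumerable} means recursively enumerable. To \emph{search} is to run through an enumerable set until an enumerable condition is confirmed.

\begin{definition}
A $C^*$-algebra~$D$ is \emph{effective} if it comes with a generating sequence $(d_n)$ and a program listing all pairs $(p,r)$ such that $p$ is a $^*$-polynomial over $\Q[\mathrm i]$ without constant term, $r\in\Q$, and $\|p(d_1,d_2,\dots)\|<r$. The elements $p(d_1,d_2,\dots)$ are called \emph{rational}. An element or a sequence is \emph{computable} if a program approximates it by rational elements to any prescribed accuracy. A $^*$-homomorphism is \emph{computable} if it maps the generators to a computable sequence. A $C^*$-algebra over~$X$ is effective if, in addition, each ideal $D(U_x)$ comes with a computable generating sequence.
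\end{definition}

Only upper bounds for norms are required. The universal unital $C^*$-algebra on finitely many contractions subject to finitely many $^*$-polynomial relations over $\Q[\mathrm i]$ is effective, because strict upper bounds are certified by sums of squares; see \cite{FNT,Fox}.

\begin{lemma}\label{lem:effective}
Effectivity passes to subalgebras and ideals generated by computable sequences, to quotients by such ideals, to finite direct sums, to $M_n(D)$, $D\otimes\Cpt$, $C([0,1],D)$ and $\Sigma D$, and to mapping cones of computable $^*$-homomorphisms. The same holds over~$X$, and the canonical maps are computable.
\end{lemma}

\begin{proof}
The norm of a computable element is approximable from above. This handles subalgebras and ideals, and shows that a computable element lying in such a subalgebra is computable there. A quotient norm is an infimum over a computable sequence. For $a\in M_n(D)$, we have $\|a\|<r$ if and only if there are a rational number $0\le s<r$ and a rational matrix~$b$ over the unitisation with $\|s^2-a^*a-b^*b\|_1<r^2-s^2$. Here $\|\cdot\|_1$ adds up $|\lambda|+\|d\|$ over all entries $\lambda+d$. The norm of a polynomial function $[0,1]\to D$ is approximated from above by its values on a grid plus a Lipschitz error. Finally, $C_\varphi$ is generated by the elements $(p,t\varphi(p))$ and $(0,t^k(1-t)d)$ with $k\ge1$ and $p,d$ rational. The same recipes give generators for the distinguished ideals.
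\end{proof}

An Abelian group is \emph{enumerated} if its elements have names in an enumerable set, the group operations are computable on names, and equality of named elements is enumerable. It is \emph{presented} if we also know a finite presentation with named generators. In that case a search rewrites any name as a word in the generators. Thus computable homomorphisms between presented groups are given by integer matrices, and their kernels and cokernels can be computed.

\begin{lemma}\label{lem:five}
Let $G_1\to G_2\to G_3\to G_4\to G_5$ be an exact sequence of enumerated groups and computable homomorphisms. If $G_1,G_2,G_4,G_5$ are presented, then so is~$G_3$.
\end{lemma}

\begin{proof}
Compute presentations of the cokernel~$C$ of $G_1\to G_2$ and of the kernel~$N$ of $G_4\to G_5$. Search for lifts to~$G_3$ of the generators of~$N$. Evaluate each relator of~$N$ on these lifts, and search for an element of~$G_2$ with the same image in~$G_3$. The resulting equations and the relations of~$C$ present~$G_3$.
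\end{proof}

If $D$ is effective, then $\K_1(D)$ is enumerated. A name is a rational matrix~$a$ over~$D$ with $1+a$ invertible; invertibility is certified by a rational approximate inverse. Two names are equal in $\K_1(D)$ if and only if, after padding with zeros, the corresponding matrices are joined by a chain of rational invertibles~$y_i$ with $\|y_{i+1}-y_i\|\,\|y_i^{-1}\|<1$. A computable~$a$ with $1+a$ invertible is named by any close enough rational approximation, so computable $^*$-homomorphisms induce computable maps. If $D$ is stable, each class has a name in~$D$ itself, which we can find by a search.

We identify $\K_0(D)$ with $\K_1(\Sigma D)$. The Bott isomorphism $\K_1(D)\to\K_1(\Sigma^2D)$ is computable, since it is given by
\[
1+a\mapsto(1+p\otimes a)(1+p_\infty\otimes a)^{-1},
\]
where $p$ is the Bott projection on the $2$-sphere and $p_\infty$ is its value at the base point.

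\begin{definition}
An effective $C^*$-algebra~$D$ is \emph{marked} if $\K_0(D)$ and $\K_1(D)$ are presented. An effective $C^*$-algebra over~$X$ is \emph{marked} if $D(\{x\})$ is marked for every $x\in X$.
\end{definition}

\begin{lemma}\label{lem:marked}
Markings pass to $\Sigma D$ and $D\otimes\Cpt$, and in both directions along computable $^*$-homomorphisms that are bijective on $\K$-theory. The mapping cone of a computable $^*$-homomorphism between marked algebras is marked. If $I\subseteq D$ is an ideal generated by a computable sequence and two of $I$, $D$, $D/I$ are marked, then so is the third.
\end{lemma}

\begin{proof}
The first sentence follows from the Bott isomorphism and a search for preimages. The maps in the Puppe sequence are induced by computable $^*$-homomorphisms, so Lemma~\ref{lem:five} applies to mapping cones. Let $\iota\colon I\to D$ and $\pi\colon D\to D/I$ be the obvious maps. Both $I\to C_\pi$ and $C_\iota\to\Sigma(D/I)$ are bijective on $\K$-theory. This settles the two cases in which $D$ is marked. In the remaining case $C_\pi$ and $D/I$ are marked, and we apply Lemma~\ref{lem:five} to the Puppe sequence of~$\pi$.
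\end{proof}

In particular, all subquotients $D(Y)$ of a marked algebra over~$X$ are marked, and mapping cones over~$X$ of computable maps between marked algebras are marked.

\section{Computing equivariant \texorpdfstring{$\KK$}{KK}-groups}

In this section we compute $\KK_*(X;A,B)$ by replacing $A$ with an iterated mapping cone. It is convenient to stabilise at every step, so we put
\[
SD=\Sigma D\otimes\Cpt,\qquad C(\varphi)=C_\varphi\otimes\Cpt
\]
for $\varphi\colon P\to D$. The functor~$S$ is an autoequivalence of the Kasparov category with $S^2\cong\id$. Up to sign, there is an exact triangle
\begin{equation}\label{eq:cone}
SP\xrightarrow{S\varphi}SD\xrightarrow{\iota}C(\varphi)\xrightarrow{q}P\otimes\Cpt .
\end{equation}
Let $P_x=i_xC_0(0,1)$, so that $\KK(X;P_x,D)\cong\K_1(D(U_x))$. If $a\in D(U_x)$ is a name, the unitary part~$u$ of $1+a$ is computable by the binomial series. The class of~$a$ then corresponds to the computable $^*$-homomorphism
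\[
\hat a\colon P_x\to D,\qquad e^{2\pi\mathrm it}-1\mapsto u-1.
\]

\begin{definition}
The zero algebra is the \emph{cell algebra} of length~$0$. If $R$ is a cell algebra of length~$\ell$, then $SR$ and the algebras $C(\hat a)$, for $x\in X$ and names $a\in R(U_x)$, are cell algebras of length $\ell+1$.
\end{definition}

Cell algebras are stable, marked and of finite type. The finite sequences of choices defining them form an enumerable set.

\begin{lemma}\label{lem:cells}
Every object of finite type is equivalent to a cell algebra.
\end{lemma}

\begin{proof}
The class of objects equivalent to cell algebras contains~$0$ and is closed under suspension. It is closed under cones of morphisms from~$P_x$, because each such morphism into a cell algebra is the class of some~$\hat a$. Hence it is closed under cones of morphisms from $i_x\C$ and $\Sigma i_x\C$. In Lemma~\ref{lem:tower}, let $F_k$ be the fibre of $A\to A_k$. Then $F_0=0$ and $F_m=A$, and $F_{k+1}$ is a cone of a morphism $\Sigma Q_k\to F_k$ by the octahedral axiom.
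\end{proof}

\begin{definition}
Let $R$ and $B$ be effective over~$X$. A \emph{roof} of level~$j$ from $R$ to~$B$ is a diagram
\[
S^jR\xrightarrow{\ \varphi\ }D\xleftarrow{\ \omega\ }S^jB
\]
of computable $^*$-homomorphisms over~$X$ in which $D$ is effective and $\omega$ is an equivalence. Its \emph{class} is the element $\alpha\in\KK(X;R,B)$ with $S^j\alpha=\omega^{-1}\varphi$.
\end{definition}

We never have to test that $\omega$ is an equivalence; it will be one by construction. Applying~$S$ raises the level without changing the class. A roof can be composed with a computable $^*$-homomorphism into~$R$. The maps $\alpha_*\colon\K_*(R(U))\to\K_*(B(U))$ are computable: make $j$ even, apply the Bott map and~$\varphi$, and search for a preimage under the Bott map followed by~$\omega$.

\begin{lemma}\label{lem:sums}
From finitely many roofs from $R$ to~$B$, one can compute a roof for any integer combination of their classes.
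\end{lemma}

\begin{proof}
The zero class has the roof $(0,\id)$, so it suffices to form differences. Let $(\varphi_i,\omega_i)$ be roofs of the same level~$j$ with targets~$D_i$ and classes~$\alpha_i$, for $i=1,2$. Let $E$ be $C(\cdot)$ of the map $(\omega_1,\omega_2)\colon S^jB\to D_1\oplus D_2$, and let $\iota_i\colon SD_i\to E$ be the components of~$\iota$. By~\eqref{eq:cone}, we have $\iota_1S\omega_1+\iota_2S\omega_2=0$, and $\iota_1$ is an equivalence because $\omega_2$ is one. The class of the $^*$-homomorphism $\iota\circ S(\varphi_1,\varphi_2)$ is
\[
\iota_1S\varphi_1+\iota_2S\varphi_2=\iota_1S\omega_1\circ S^{j+1}(\alpha_1-\alpha_2).
\]
Together with $\iota_1\circ S\omega_1$, it forms the required roof.
\end{proof}

The next lemma is the main step. It extends a morphism across a cell without choosing a null-homotopy.

\begin{lemma}\label{lem:extend}
Let $a\in R(U_x)$ be a name, and suppose that the class~$\alpha$ of a given roof from $R$ to~$B$ satisfies $\alpha\circ\hat a=0$. Then one can compute a roof from $C(\hat a)$ to~$SB$ whose class~$\alpha'$ satisfies $\alpha'\circ\iota=S\alpha$.
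\end{lemma}

\begin{proof}
Let $(\varphi,\omega)$ be the roof, with target~$D$ and even level~$j$. Put $E=C(\varphi\circ S^j\hat a)$, with inclusion $\iota_E\colon SD\to E$. Reordering tensor factors and using the functoriality of mapping cones, we get a computable map
\[
\Phi\colon S^jC(\hat a)\cong C(S^j\hat a)\to E .
\]
Its restriction to $S^{j+1}R$ is $\iota_E\circ S\varphi$ composed with a cyclic permutation of $j+1$ copies of $C_0(0,1)\otimes\Cpt$. This permutation is even, so $\Phi\circ S^j\iota=\iota_E\circ S\varphi$ in $\KK(X)$.

Since $\varphi\circ S^j\hat a=0$ in $\KK(X)$, the map $q\colon E\to S^jP_x\otimes\Cpt$ is a split epimorphism there. So we can search for a name $b\in E(U_x)$ whose image generates the group $\K_1(S^jP_x\otimes\Cpt)\cong\Z$. Then $q\circ\hat b$ is an equivalence, and hence so is
\[
(\iota_E,\hat b)\colon SD\oplus P_x\to E.
\]
Let $\kappa\colon SE\to C(\hat b)$ be the inclusion. By~\eqref{eq:cone}, the map $\kappa\circ S\iota_E$ is an equivalence. Therefore
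\[
S^{j+1}C(\hat a)\xrightarrow{\ \kappa\circ S\Phi\ }C(\hat b)\xleftarrow{\ \kappa\circ S\iota_E\circ S^2\omega\ }S^{j+1}(SB)
\]
is a roof. Its class satisfies $S^{j+1}(\alpha'\circ\iota)=(S^2\omega)^{-1}S^2\varphi=S^{j+2}\alpha$.
\end{proof}

\begin{proposition}\label{pro:generators}
Let $R$ be a cell algebra of length~$\ell$, let $B$ be marked over~$X$, and let $d\ge\ell$. One can compute finitely many roofs whose classes generate $\KK(X;R,S^dB)$.
\end{proposition}

\begin{proof}
We use induction on~$\ell$; the case $R=0$ is trivial. Suppose that we have generators $\alpha_1,\dots,\alpha_r$ for $R$ and $B'=S^dB$. A roof of level $j+1$ from $R$ to~$B'$ is a roof of level~$j$ from $SR$ to~$SB'$, which handles the cell algebra~$SR$. For $C(\hat a)$ with $a\in R(U_x)$, the triangle~\eqref{eq:cone} gives an exact sequence
\begin{multline}\label{eq:long}
\KK(X;R,SB')\to\K_1(SB'(U_x))\xrightarrow{q^*}\KK(X;C(\hat a),SB')\\
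\xrightarrow{S^{-1}\iota^*}\KK(X;R,B')\to\K_1(B'(U_x)),
\end{multline}
in which both outer maps are $\alpha\mapsto\alpha_*[1+a]$.

The last group is presented, so we can compute a basis of the lattice of all $n\in\Z^r$ with $\sum n_i(\alpha_i)_*[1+a]=0$. The corresponding combinations $\sum n_i\alpha_i$ generate the kernel of the last map. We lift them to $C(\hat a)$ by Lemmas \ref{lem:sums} and~\ref{lem:extend}. For a name $w\in SB'(U_x)$, the class $q^*[1+w]$ has the roof
\[
C(\hat a)\xrightarrow{(\hat w\otimes\id)\circ q}SB'\otimes\Cpt\longleftarrow SB',
\]
where the second map is the corner embedding. We add these roofs for $w$ running through generators of $\K_1(SB'(U_x))$. By exactness, we now have a generating set.
\end{proof}

\begin{proposition}\label{pro:presented}
In the situation of Proposition~\textup{\ref{pro:generators}}, one can compute a finite presentation of $\KK(X;R,S^dB)$.
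\end{proposition}

\begin{proof}
We first show that vanishing of the class of a roof $(\varphi,\omega)$ of level~$j$ from $R$ to~$S^dB$ is an enumerable condition. The class vanishes if and only if $q\colon C(\varphi)\to S^jR\otimes\Cpt$ is a split epimorphism. Choose $e\ge\ell$ with $e+j$ even. Then $q$ splits if and only if there is $\theta\in\KK(X;R,S^eC(\varphi))$ such that $S^eq\circ\theta$ is bijective on~$\XK$. The target of~$\omega$ is marked, and hence so is~$C(\varphi)$. So Proposition~\ref{pro:generators} allows us to run through all~$\theta$ and test this.

Thus $\KK(X;R,S^dB)$ is an enumerated group, with integer combinations of the generators as names, and a search converts any roof into a name. All maps in~\eqref{eq:long} are therefore computable. The claim follows from Lemma~\ref{lem:five} by induction on~$\ell$.
\end{proof}

For a marked algebra~$A$ over~$X$, let $G_A$ be the presented group $\bigoplus_U\K_*(A(U))$, where $U$ runs through all open subsets of~$X$.

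\begin{theorem}\label{thm:KK}
There is an algorithm that takes a finite $T_0$-space~$X$ and marked $C^*$-algebras $A$ and~$B$ over~$X$ with $A\in\Boot(X)$, and computes
\begin{itemize}
\item finite presentations of $\KK_0(X;A,B)$ and $\KK_1(X;A,B)$,
\item generators of the image $H_{AB}$ of $\KK_0(X;A,B)$ in $\Hom(G_A,G_B)$.
\end{itemize}
\end{theorem}

\begin{proof}
Search through all cell algebras~$R$, all even integers $d$ not less than the length of~$R$, and all integer combinations~$\theta$ of the generators of $\KK(X;R,S^dA)$, until $\theta$ is bijective on~$\XK$. The search succeeds by Lemma~\ref{lem:cells}, and $\theta$ is then an equivalence. The map $\alpha\mapsto S^d\alpha\circ\theta$ identifies $\KK_i(X;A,B)$ with $\KK(X;R,S^{d+i}B)$, to which Proposition~\ref{pro:presented} applies. For $i=0$, we recover $\alpha_*$ from $(S^d\alpha\circ\theta)_*$, from $\theta_*^{-1}$ and from the Bott isomorphisms.
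\end{proof}

\section{Continuous-trace models}

We now describe the objects of finite type by combinatorial data.

\begin{definition}
A \emph{twisted complex}~$T$ over~$X$ consists of a finite simplicial complex~$L$, a subcomplex~$L_\emptyset$, an integral simplicial $3$-cocycle~$h$ on~$L$, and a label $\lambda(\sigma)\in X$ for every simplex $\sigma\notin L_\emptyset$. We require that $L_C=L_\emptyset\cup\lambda^{-1}(C)$ be a subcomplex for every closed set $C\subseteq X$.
\end{definition}

The labelling defines a continuous map $|L|\setminus|L_\emptyset|\to X$. Let $t_i$ be the barycentric coordinates, view $h$ as an alternating function, and put
\[
c_{ijk}=\exp\Bigl(2\pi\mathrm i\sum\nolimits_l h(i,j,k,l)\,t_l\Bigr)
\]
on the simplices containing $i,j,k$. This is a \v Cech cocycle for the cover by open stars, with class $\pm[h]$ in $H^3(L;\Z)$. Let $\Gamma(T)$ consist of the matrices $(f_{ij})$ of continuous functions on~$|L|$ such that $f_{ij}$ vanishes on $|L_\emptyset|$ and wherever $t_it_j=0$. The operations are
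\[
(fg)_{ik}=\sum\nolimits_jc_{ijk}f_{ij}g_{jk},\qquad (f^*)_{ij}=\cl{f_{ji}}.
\]
This is a continuous-trace algebra with spectrum $|L|\setminus|L_\emptyset|$, whose Dixmier--Douady class is the restriction of~$\pm[h]$ \cite{RT}. We regard it as a $C^*$-algebra over~$X$.

\begin{lemma}\label{lem:twisted_marked}
The algebra $\Gamma(T)$ is marked and of finite type.
\end{lemma}

\begin{proof}
Choose a vertex~$o$ in each simplex~$\sigma$. The maps $f\mapsto(c_{ijo}f_{ij}|_\sigma)_{i,j\in\sigma}$ embed $\Gamma(T)$ into $\bigoplus_\sigma C(\sigma,M_{\dim\sigma+1})$. By the Stone--Weierstrass theorem, $\Gamma(T)$ and its distinguished ideals are generated by matrices whose entries are monomials in the~$t_l$, and these have computable images. So $\Gamma(T)$ is effective. Filtering by simplices gives subquotients computably isomorphic to $\Sigma^nM_{n+1}$, and Lemma~\ref{lem:marked} provides the marking. All subquotients are of type~I, so $\Gamma(T)\in\Boot(X)$.
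\end{proof}

Let $\PU$ be the projective unitary group of~$\ell^2$ in the norm topology; it is a $K(\Z,2)$. Consider a finite CW-pair $(L,L_0)$ and a principal $\PU$-bundle $P\to L$ with restriction~$P_0$ to~$L_0$. Let $\Gamma$ be the algebra of equivariant continuous maps $P\to\Cpt$ vanishing on~$P_0$. Elements of $\Sigma^N\Gamma$ are based maps on the $N$-fold suspension of $P/P_0$. Hence a based map $g\colon\mathbb S^m\to\mathbb S^N\wedge P/P_0$ defines a $^*$-homomorphism
\[
g^*\colon\Sigma^N\Gamma\to C_0(\R^m,\Cpt),
\]
and so a class in $\KK_{m-N}(\Gamma,\C)$.

\begin{lemma}\label{lem:Snaith}
Every homogeneous element of $\KK_*(\Gamma,\C)$ is the class of some~$g^*$.
\end{lemma}

\begin{proof}
The construction gives natural maps $\pi^s_n(P/P_0)\to\KK_n(\Gamma,\C)$. They commute with suspensions and mapping cones, and hence, up to sign, with the long exact sequences of a triple of subcomplexes.

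The source is a module over $\pi_*^s(\PU_+)$. Let $\beta\in\pi_2^s(\PU_+)$ be the reduced class of a generator $\gamma\colon\mathbb S^2\to\PU$. Multiplying $g$ by~$\beta$ multiplies the class of~$g^*$ by the reduced part of the map $\Cpt\to C(\mathbb S^2,\Cpt)$ given by~$\gamma$. This map sends a rank-one projection to a line bundle with Chern number~$\pm1$, so its reduced part is a Bott class. We therefore obtain natural maps
\[
\pi^s_*(P/P_0)[\beta^{-1}]\to\KK_*(\Gamma,\C),
\]
where the target is regarded as $\Z$-graded and periodic. Snaith's theorem~\cite{Snaith} says that $\pi^s_*(\PU_+)[\beta^{-1}]\cong\Z[\beta,\beta^{-1}]$. So our map is bijective for a point, and thus for a single cell, over which $P$ is trivial. By the Five Lemma it is bijective for every finite pair. Finally, $\beta^{-k}g$ has the same image as~$\pm g$ when degrees are read modulo~$2$.
\end{proof}

\begin{theorem}\label{thm:models}
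Every object of finite type is equivalent to $\Gamma(T)$ for some twisted complex~$T$ over~$X$.
\end{theorem}

\begin{proof}
At first we allow finite CW-complexes~$L$, labelled as above and equipped with principal $\PU$-bundles~$P$. Write $P_C$ for the restriction of~$P$ to~$L_C$, and $\Gamma$ for the algebra of the pair $(L,L_\emptyset)$. The empty complex gives~$0$. By Lemma~\ref{lem:tower} and downward induction, it suffices to realise the fibre of any morphism $\alpha$ from such a~$\Gamma$ to $i_x\C$ or $\Sigma i_x\C$.

By \eqref{eq:adjoint} and Lemma~\ref{lem:Snaith}, the morphism~$\alpha$ is given by a map $g\colon\mathbb S^m\to\mathbb S^N\wedge P_{\cl x}/P_\emptyset$. Suspending~$g$, we may assume that $N$ is even and $m,N\ge2$. Replace $L$ by $L\times\mathbb D^N$ and $L_\emptyset$ by $L_\emptyset\times\mathbb D^N\cup L\times\mathbb S^{N-1}$. This replaces $\Gamma$ by the equivalent algebra $\Sigma^N\Gamma$, and $g$ becomes a map $\mathbb S^m\to P_{\cl x}/P_\emptyset$. Every point of~$L_{\cl x}$ is now joined to~$L_\emptyset$ by a path.

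The space $B\PU=K(\Z,3)$ is simply connected with finitely generated homotopy groups. So we can add finitely many cells to~$L_\emptyset$, extending the classifying map, until $L_\emptyset\to B\PU$ is $(m+1)$-connected. This changes neither $\Gamma$ nor $P_{\cl x}/P_\emptyset$, and it makes $P_\emptyset$ $m$-connected. By homotopy excision \cite[Proposition~4.28]{Hatcher}, the map $\pi_m(P_{\cl x})\to\pi_m(P_{\cl x}/P_\emptyset)$ is onto. Thus we may assume that $g$ comes from a map $\tilde g\colon\mathbb S^m\to P_{\cl x}$ which sends the base point into~$P_\emptyset$ and whose projection $f\colon\mathbb S^m\to L_{\cl x}$ is cellular.

Attach a cell with label~$x$ along~$f$, and extend $P$ over it using the trivialisation of $f^*P$ given by~$\tilde g$. The new algebra is
\[
\{(s,s')\in\Gamma\oplus C(\mathbb D^{m+1},\Cpt)\mid s\circ\tilde g=s'|_{\mathbb S^m}\}.
\]
As $\mathbb D^{m+1}$ is the reduced cone on~$\mathbb S^m$, this is the mapping cone of $g^*\colon\Gamma\to i_xC_0(\R^m,\Cpt)$. It is therefore a fibre of~$\alpha$.

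It remains to make $L$ simplicial. We build, one cell at a time, a labelled simplicial complex~$L'$ and a map $L'\to L$ that restricts to homotopy equivalences $L'_C\to L_C$ for all closed~$C$. For a cell with label~$x$, we lift its attaching map up to homotopy to a simplicial map into~$L'_{\cl x}$, attach a simplicial mapping cone as in \cite[Theorem~2C.5]{Hatcher}, and label the new simplices by~$x$. Cells of~$L_\emptyset$ are treated in the same way. Pulling back sections is bijective on the $\K$-theory of all distinguished quotients, so it is an equivalence. By the Dixmier--Douady classification, the algebra of~$L'$ is isomorphic over~$X$ to $\Gamma(T)\otimes\Cpt$ for a suitable cocycle~$h$.
\end{proof}

\begin{remark}
The cocycle cannot be omitted. Let $X$ be the set of simplices of the $3$-sphere $L=\partial\Delta^4$, labelled by themselves, with $L_\emptyset$ empty. Write $\Gamma_h$ for the algebra with cocycle~$h$, so that $\Gamma_h^{\mathrm{op}}\cong\Gamma_{-h}$. Fix a generator~$h$ and a bundle $\mathcal A$ of compact operators with the same Dixmier--Douady class as~$\Gamma_h$.

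For $B$ over~$X$, let $F(B)$ consist of the compatible families of sections of $\mathcal A\otimes B(\cl\sigma)$ over the closed dual cells~$D(\sigma)$. The functor $\K_*\circ F$ is stable, split-exact and homotopy invariant, so it is invariant under equivalence. The algebra $F(\Gamma_{h'})$ has continuous trace and spectrum $\bigcup_\sigma D(\sigma)\times\sigma$. The two projections from this space to~$|L|$ are homotopic, and they are homotopy equivalences because their fibres are contractible. So $\K_*(F(\Gamma_{h'}))$ is the $\K$-theory of~$\mathbb S^3$ twisted by $h+h'$. This is $\Z^2$ for $h'=-h$ and $\Z/2$ for $h'=h$ \cite{Rosenberg}. Thus $\Gamma_h$ is not equivalent to its opposite, and hence not to any commutative algebra over~$X$.
\end{remark}

\section{Classification of Kirchberg \texorpdfstring{$X$}{X}-algebras}

The group $H_{AB}$ in Theorem~\ref{thm:KK} is usually infinite, so a search cannot show that it contains no isomorphism. For this we use the following consequence of the work of Grunewald and Segal.

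\begin{theorem}[Boyle--Steinberg \cite{BS}]\label{thm:BS}
There is an algorithm that decides whether two representations of a finite quiver by finitely presented Abelian groups are isomorphic.
\end{theorem}

\begin{theorem}\label{thm:decide}
There is an algorithm that takes a finite $T_0$-space~$X$, marked $C^*$-algebras $A,B\in\Boot(X)$ and classes $g_A\in\K_0(A)$, $g_B\in\K_0(B)$, and decides whether some equivalence $A\to B$ maps $g_A$ to~$g_B$.

In particular, stable isomorphism over~$X$ is decidable for marked Kirchberg $X$-algebras in $\Boot(X)$. So is isomorphism over~$X$ for the unital ones, given the classes of their units.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:KK}, we can compute generators of $H_{CD}\subseteq\Hom(G_C,G_D)$ for all $C,D\in\{A,B\}$. These groups contain the identities and are closed under composition. The required equivalence exists if and only if some $\eta\in H_{AB}$ has an inverse in $H_{BA}$ and maps $g_A$ to~$g_B$.

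For $D\in\{A,B\}$, let $M_D$ be the quiver representation with the four groups $H_{AD}$, $H_{BD}$, $G_D$, $\Z$ and the following maps, where $C,C'\in\{A,B\}$:
\begin{itemize}
\item $H_{CD}\to H_{C'D}$, $\xi\mapsto\xi\circ f$, for each chosen generator $f$ of $H_{C'C}$;
\item $H_{CD}\to G_D$, $\xi\mapsto\xi(g)$, for each chosen generator $g$ of~$G_C$;
\item $\Z\to G_D$, $1\mapsto g_D$.
\end{itemize}
The quiver does not depend on~$D$, and all the data are computable. An element~$\eta$ as above induces an isomorphism $M_A\cong M_B$.

Conversely, let $\Theta\colon M_A\to M_B$ be an isomorphism. Replacing it by $-\Theta$ if necessary, we may assume that it is the identity on~$\Z$. Put $\eta=\Theta(\id_{G_A})\in H_{AB}$. The maps of the first kind show that $\Theta(f)=\eta\circ f$ for all $f\in H_{CA}$. By surjectivity, $\eta\eta'=\id$ for some $\eta'\in H_{BA}$. Since $\Theta(\eta'\eta)=\eta=\Theta(\id)$, also $\eta'\eta=\id$. The maps of the second kind show that $\Theta=\eta$ on~$G_A$, and the last map gives $\eta(g_A)=g_B$.

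So it remains to decide whether $M_A\cong M_B$, which Theorem~\ref{thm:BS} does. The last assertions follow from Theorem~\ref{thm:Kirchberg}, taking $g_A=g_B=0$ in the stable case.
\end{proof}

Running through the finitely many homeomorphisms between two primitive ideal spaces, we can also decide isomorphism of the underlying $C^*$-algebras.

For a twisted complex~$T$, let $A_T$ be the stable Kirchberg $X$-algebra equivalent to~$\Gamma(T)$. Every $g\in\K_0(\Gamma(T))\cong\K_0(A_T)$ is the class of a full projection \cite[\S3]{Bentmann}; let $A_{T,g}$ be the corresponding corner. Both algebras are well defined up to isomorphism over~$X$ by Theorem~\ref{thm:Kirchberg}.

\begin{theorem}\label{thm:classification}
Let $X$ be any finite $T_0$-space.
\begin{enumerate}
\item Up to isomorphism over~$X$, the stable Kirchberg $X$-algebras of finite type are exactly the algebras~$A_T$, and the unital ones are exactly the algebras~$A_{T,g}$.
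\item It is decidable whether $A_T\cong A_{T'}$ over~$X$, and whether $A_{T,g}\cong A_{T',g'}$ over~$X$.
\item In both cases, an algorithm lists the isomorphism classes without repetition. Another one finds the position in this list of any marked member of the class \textup(given, in the unital case, the class of its unit\textup).
\end{enumerate}
\end{theorem}

\begin{proof}
The first part combines Theorems \ref{thm:Kirchberg} and~\ref{thm:models}. The second follows from Lemma~\ref{lem:twisted_marked} and Theorem~\ref{thm:decide}. For the third, enumerate all $T$ or all $(T,g)$ and discard each entry that is equivalent to an earlier one. A given algebra is located by comparing it with the entries in turn.
\end{proof}

\begin{remark}
It is not enough to give the $\K$-groups as abstract groups, even if $X$ is a point. Let $k_n=2$ if a given Turing machine halts at step~$n$, and $k_n=1$ otherwise. The algebra $\Cuntz_\infty\otimes\bigotimes_nM_{k_n}$ is effective, with $\K_0\cong\Z$ and $\K_1=0$. It is isomorphic to~$\Cuntz_\infty$ if and only if the machine never halts.
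\end{remark}

\section{Vanishing patterns of Kirchberg \texorpdfstring{$X$}{X}-algebras}

The \emph{vanishing pattern} of a $C^*$-algebra~$A$ over~$X$ is the set of pairs $(Y,i)$, with $Y\subseteq X$ locally closed and $i\in\Z/2$, such that $\K_i(A(Y))=0$. It is a very coarse part of filtrated $\K$-theory, and yet its range cannot be determined. We use Slobodskoi's theorem (\cite{Slobodskoi}, see also~\cite{BW}): there is a finitely presented group~$G$ for which no algorithm decides whether a word is trivial in all finite quotients of~$G$.

\begin{theorem}\label{thm:range}
No algorithm decides, given a finite $T_0$-space~$X$ and a set of pairs $(Y,i)$, whether this set is the vanishing pattern of a stable Kirchberg $X$-algebra of finite type. The same holds for stable Kirchberg $X$-algebras in $\Boot(X)$ with arbitrary $\K$-theory.
\end{theorem}

\begin{proof}
Given a word~$w$ in Slobodskoi's group~$G$, construct a finite connected simplicial complex~$L$ with fundamental group~$G$ and an embedded simplicial circle representing~$w$. For instance, glue a mapping cylinder of the loop~$w$ to a presentation complex. Divide the circle into an edge~$e$ with end points $a,b$ and an arc~$\gamma$ with vertices $a=v_0,\dots,v_n=b$, where $n\ge2$.

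Let $X$ consist of the simplices of~$L$ and one further closed point~$*$. The closure $\cl\sigma$ of a simplex consists of its faces, together with~$*$ if $\sigma$ contains $a$ or~$b$. Consider the following conditions on an algebra~$A$ over~$X$:
\begin{enumerate}
\item $\K_*(A(\cl\tau\setminus\cl\sigma))=0$ whenever $\sigma$ is a face of~$\tau$;
\item $\K_0(A(\{*\}))\ne0$;
\item $\K_1(A(\cl\gamma))=0$.
\end{enumerate}
We claim that some~$A$ of finite type satisfies them if and only if $w$ is non-trivial in a finite quotient of~$G$. Only finitely many patterns are compatible with the three conditions, so the claim and Theorem~\ref{thm:Kirchberg} prove the first assertion.

Suppose that $A$ satisfies the conditions. By~(1), the groups $M(\sigma)=\K_0(A(\cl\sigma))$ and the restriction maps form a local system on~$L$. Put $V=\K_0(A(\{*\}))$. The restriction maps $\pi_a\colon M(a)\to V$ and $\pi_b\colon M(b)\to V$ correspond to each other under transport along~$e$, since they agree on~$M(e)$.

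Let $C_1$ be the closure of the arc from $v_0$ to~$v_{n-1}$, and let $C_2$ be the closure of the last edge of~$\gamma$. Then $C_1\cup C_2=\cl\gamma$ and $C_1\cap C_2=\{v_{n-1},*\}$. By~(1) and induction over the edges, both groups $\K_0(A(C_i))$ restrict isomorphically to $M(v_{n-1})$. By~(3) and the Mayer--Vietoris sequence, the difference of the restriction maps
\[
\K_0(A(C_1))\oplus\K_0(A(C_2))\to M(v_{n-1})\oplus V
\]
is surjective. Hence so is $\pi_at_a-\pi_bt_b\colon M(v_{n-1})\to V$, where $t_a$ and $t_b$ denote transport along~$\gamma$ to $a$ and~$b$. This map would vanish if $w$ acted trivially on the local system. By~(2), therefore, $w$ acts non-trivially on~$M(a)$. As $M(a)$ is finitely generated, $w$ acts non-trivially on some finite group $M(a)/kM(a)$.

Conversely, suppose that $w$ is non-trivial in a finite quotient. Let $\tilde L\to L$ be the corresponding regular covering, and let $W$ be obtained from~$\tilde L$ by collapsing one lift of~$e$ to a point. Map this point to $*\in X$, and every other point of~$W$ to the simplex of~$L$ whose interior lies below it. This map is continuous, so $A=C(W)$ is an algebra of finite type over~$X$. The preimage of~$\cl\sigma$ has one contractible component for each lift of~$\sigma$, which gives~(1). Condition~(2) is clear. The preimage of~$\cl\gamma$ consists of the lifts of~$\gamma$, with the initial point of one lift glued to the end point of another. These two lifts are distinct because $w$ is non-trivial in the quotient. So the preimage is a disjoint union of arcs, and (3) holds.

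For the second assertion, take a finitely presented group with unsolvable word problem and use the universal covering, with $A=C_0(W)$. The same argument shows that the conditions can be met in $\Boot(X)$ if and only if $w\ne1$.
\end{proof}

\section{Higher-rank Cuntz--Krieger algebras}

We close with a class of examples for which the marking need not be supplied. Let $\Lambda$ be a $k$-graph \cite{KP} with finitely many vertices and edges and without sources; we call it a \emph{finite $k$-graph} for short. The algebra $C^*(\Lambda)$ is generated by orthogonal projections~$p_v$ with sum~$1$ and partial isometries~$s_e$, one for each edge. The relations are $s_e^*s_e=p_{s(e)}$, the equations $s_es_f=s_{f'}s_{e'}$ for $ef=f'e'$, and $p_v=\sum s_es_e^*$, where $e$ runs through the edges of any one colour with range~$v$. In particular, $C^*(\Lambda)$ is effective.

\begin{proposition}\label{pro:graphK}
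There is an algorithm that computes a marking of $C^*(\Lambda)$, and hence its $\K$-theory, for every finite higher-rank graph~$\Lambda$.
\end{proposition}

\begin{proof}
We use induction on~$k$ and the description of $C^*(\Lambda)$ as an iterated Cuntz--Pimsner algebra (compare~\cite{Deaconu}). For $k=0$ the algebra is~$\C^{\Lambda^0}$. Let $F$ be the set of edges of colour~$k$, and let $D$ be the algebra of the $(k-1)$-graph obtained by deleting them. It is marked by induction, and it embeds unitally in $C^*(\Lambda)$ by the gauge-invariant uniqueness theorem~\cite{KP}.

Since $\sum_{e\in F}s_es_e^*=1$, the formula $\rho(d)=(s_e^*ds_f)_{e,f\in F}$ defines an injective $^*$-homomorphism on~$D$. By the factorisation rules, the entries of~$\rho$ on a generator of~$D$ are generators of~$D$ or zero. So $\rho$ makes $\bigoplus_{e\in F}p_{s(e)}D$ into a correspondence over~$D$, with injective left action by compact operators. Its Toeplitz algebra~$\mathcal T$ is generated by~$D$ and elements~$t_e$ subject to
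\[
t_e^*t_f=\delta_{ef}\,p_{s(e)},\qquad dt_f=\sum\nolimits_et_e\,\rho(d)_{ef},
\]
where $d$ runs through the generators of~$D$ and their adjoints. This is a finite presentation, so $\mathcal T$ is effective. Let $J$ be the ideal generated by $p=1-\sum t_et_e^*$. Comparing relations, we see that $t_e\mapsto s_e$ identifies $\mathcal T/J$ with $C^*(\Lambda)$.

The computable maps $D\to\mathcal T$, $d\mapsto d$, and $D\to J$, $d\mapsto dp$, are bijective on $\K$-theory \cite[\S8]{Katsura}. By Lemma~\ref{lem:marked}, the algebras $\mathcal T$, $J$ and $\mathcal T/J$ are marked.
\end{proof}

\begin{theorem}\label{thm:graphs}
There is an algorithm that takes two finite higher-rank graphs, possibly of different ranks, whose $C^*$-algebras are purely infinite and have finitely many ideals, and decides whether these algebras are isomorphic and whether they are stably isomorphic.
\end{theorem}

\begin{proof}
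A torus has no non-trivial finite quotient, so all ideals of $C^*(\Lambda)$ are gauge-invariant. By \cite[Theorem~5.2]{RSY}, they are the ideals~$I_H$ generated by the projections of the saturated hereditary sets~$H$ of vertices. From these sets we compute the primitive ideal space~$X$ and an effective structure over~$X$. By the same theorem, the algebra of the subgraph on~$H$ is a full corner in~$I_H$, and every subquotient is Morita equivalent to the algebra of a finite $k$-graph. Such algebras are nuclear and lie in the bootstrap class \cite[Theorem~5.5]{KP}. So $C^*(\Lambda)$ is a unital Kirchberg $X$-algebra in $\Boot(X)$, and it is marked over~$X$ by Proposition~\ref{pro:graphK} and Lemma~\ref{lem:marked}. Now apply Theorem~\ref{thm:decide} for each homeomorphism between the two primitive ideal spaces.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} M. Ando, A. J. Blumberg and D. Gepner, \emph{Twists of $K$-theory and TMF}, Proc. Sympos. Pure Math. \textbf{81} (2010), 27--63.

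\bibitem{Bentmann} R. Bentmann, \emph{Kirchberg $X$-algebras with real rank zero and intermediate cancellation}, arXiv:1301.6652.

\bibitem{Bentmann:order} R. Bentmann, \emph{Homotopy-theoretic $E$-theory and $n$-order}, arXiv:1302.6924.

\bibitem{BK} R. Bentmann and M. K\"ohler, \emph{Universal coefficient theorems for $C^*$-algebras over finite topological spaces}, arXiv:1101.5702.

\bibitem{BM} R. Bentmann and R. Meyer, \emph{A more general method to classify up to equivariant KK-equivalence}, arXiv:1405.6512.

\bibitem{BS} M. Boyle and B. Steinberg, \emph{Decidability of flow equivalence and isomorphism problems for graph $C^*$-algebras and quiver representations}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem{BW} M. R. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. \textbf{202} (2015), 839--874.

\bibitem{Brown} E. H. Brown, Jr., \emph{Finite computability of Postnikov complexes}, Ann. of Math. \textbf{65} (1957), 1--20.

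\bibitem{Deaconu} V. Deaconu, \emph{Iterating the Pimsner construction}, New York J. Math. \textbf{13} (2007), 199--213.

\bibitem{EGMM} C. J. Eagle, I. Goldbring, T. H. McNicholl and R. Miller, \emph{Computable $K$-theory for $C^*$-algebras: UHF algebras}, preprint, 2025.

\bibitem{ERRS} S. Eilers, G. Restorff, E. Ruiz and A. P. W. S{\o}rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. \textbf{170} (2021), 2421--2517.

\bibitem{Evans} D. G. Evans, \emph{On the $K$-theory of higher rank graph $C^*$-algebras}, New York J. Math. \textbf{14} (2008), 1--31.

\bibitem{Fox} A. Fox, \emph{Computable presentations of $C^*$-algebras}, J. Symb. Log. \textbf{89} (2024).

\bibitem{FNT} T. Fritz, T. Netzer and A. Thom, \emph{Can you compute the operator norm?}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4265--4276.

\bibitem{Gabe} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024); arXiv:1910.06504.

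\bibitem{GS} F. Grunewald and D. Segal, \emph{Some general algorithms. I: Arithmetic groups}, Ann. of Math. \textbf{112} (1980), 531--583.

\bibitem{Hashimoto} N. Hashimoto, \emph{Equivalence of categories of bivariant K-theory for $C^*$-algebras over topological spaces via reflection functors}, arXiv:2608.22317.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem{Katsura} T. Katsura, \emph{On $C^*$-algebras associated with $C^*$-correspondences}, J. Funct. Anal. \textbf{217} (2004), 366--401.

\bibitem{Kirchberg} E. Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, $C^*$-algebras (M\"unster, 1999), Springer, 2000, 92--141.

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Infinite non-simple $C^*$-algebras: absorbing the Cuntz algebra $\mathcal O_\infty$}, Adv. Math. \textbf{167} (2002), 195--264.

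\bibitem{KP} A. Kumjian and D. Pask, \emph{Higher rank graph $C^*$-algebras}, New York J. Math. \textbf{6} (2000), 1--20.

\bibitem{MN:Bootstrap} R. Meyer and R. Nest, \emph{$C^*$-algebras over topological spaces: the bootstrap class}, M\"unster J. Math. \textbf{2} (2009), 215--252.

\bibitem{MN:Filtrated} R. Meyer and R. Nest, \emph{$C^*$-algebras over topological spaces: filtrated K-theory}, Canad. J. Math. \textbf{64} (2012), 368--408.

\bibitem{NW} A. Nabutovsky and S. Weinberger, \emph{Algorithmic aspects of homeomorphism problems}, Contemp. Math. \textbf{231} (1999), 245--250.

\bibitem{PR} C. Pasnicu and M. R{\o}rdam, \emph{Purely infinite $C^*$-algebras of real rank zero}, J. Reine Angew. Math. \textbf{613} (2007), 51--73.

\bibitem{RSY} I. Raeburn, A. Sims and T. Yeend, \emph{Higher-rank graphs and their $C^*$-algebras}, Proc. Edinb. Math. Soc. \textbf{46} (2003), 99--115.

\bibitem{RT} I. Raeburn and J. L. Taylor, \emph{Continuous trace $C^*$-algebras with given Dixmier--Douady class}, J. Austral. Math. Soc. Ser. A \textbf{38} (1985), 394--407.

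\bibitem{Rosenberg} J. Rosenberg, \emph{Continuous-trace algebras from the bundle theoretic point of view}, J. Austral. Math. Soc. Ser. A \textbf{47} (1989), 368--381.

\bibitem{Slobodskoi} A. M. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika \textbf{20} (1981), 207--230.

\bibitem{Snaith} V. Snaith, \emph{Localized stable homotopy of some classifying spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{89} (1981), 325--330.

\end{thebibliography}

\end{document}
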